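\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sL}{\mathscr{L}}
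\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}

\title[Frobenius classes at prime values of polynomials]{Frobenius classes at prime values of polynomials over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Chebotarev density theorem for the simultaneous prime values of separable polynomials over $\Fq[T]$. It has a power saving, and it holds for every fixed $q$ that is large in terms of the degrees of the polynomials and the character degrees of the Galois groups. The only constraints on the Frobenius classes are those given by class field theory. The proof rests on a vanishing theorem for spaces of ordered roots, which we obtain by making pairs of roots collide at infinity and applying the K\"unneth formula for nearby cycles. We also determine the first joint moments of the Sato--Tate angles of elliptic curves along prime values.
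\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Bateman and Horn \cite{BH} predicts how often several polynomials are simultaneously prime. Chebotarev's theorem describes how primes decompose in a Galois extension. One would like a statement containing both, which would say, for example, how often two twin primes both split completely in a given $A_5$-extension. In an abelian extension a splitting condition is a congruence condition, so the question is already part of the Bateman--Horn conjecture. In a non-abelian extension it is not. The same distinction explains why arguments based on Schinzel's hypothesis in the fibration method need abelian splitting fields; see Harpaz and Wittenberg \cite{HW}. Over the integers, sieve methods produce bounded gaps between primes with a prescribed Frobenius class \cite{Thorner} or Sato--Tate angle \cite{GKPPS}, but they do not reach a prescribed gap.

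Over $\Fq[T]$, Conrad, Conrad and Gross \cite{CCG} showed that the expected count of prime values can fail for inseparable polynomials. For separable polynomials much is known when the degree of the argument is fixed and $q\to\infty$: see Bary-Soroker \cite{BS} and Entin \cite{Entin} for prime values, and \cite{BGKS} for Frobenius classes in short intervals. The closer analogue of the classical problem keeps $q$ fixed. There Sawin and Shusterman counted twin primes \cite{SS1} and prime values of $X^2+D$ \cite{SS2} when $q$ is a large power of an odd prime. Gou, Wang and Xu \cite{GWX} have recently approached Landau's problems through ratios of $L$-functions, including over large function fields of odd characteristic. We solve the non-abelian problem for fixed large $q$, in every characteristic.

Let $F_1,\dots,F_s\in\Fq[T][X]$ be irreducible and separable over $\Fq(T)$, pairwise non-proportional, and with monic leading coefficients. Put $F=\prod_a F_a$, $n_a=\deg_X F_a$ and $n=\sum_a n_a$, and let $L_a=\Fq(T)[X]/(F_a)$. If $F_a(f)$ is a prime of large degree, there is a unique prime $\mathfrak p_a(f)$ of $L_a$ above it at which $X\equiv f$. For $F_a=X+h_a$ this is just the prime $f+h_a$.

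Fix an integer $h\ge0$ and a monic $M\in\Fq[T]$ divisible by the leading coefficient and the discriminant of $F$. A \emph{box} of dimension $N$ is a set
\[ \mathcal A=\{f_0+Mg : g\in\Fq[T],\ \deg g<N\}, \]
where $f_0$ is monic of degree $N+\deg M+h$ and $F(f_0)$ is prime to $M$. There are boundedly many boxes of each dimension, and together they contain all monic $f$ of large degree at which every $F_a$ is prime. For large $N$, each $F_a(f)$ with $f\in\mathcal A$ is monic, of a degree $k_a$ that does not depend on $f$. Let $\mathcal P\subset\mathcal A$ be the set of $f$ for which all the $F_a(f)$ are prime. Put
\[ \mathfrak S=\prod_{P}\Bigl(1-\frac{\omega(P)}{q^{\deg P}}\Bigr)\Bigl(1-\frac1{q^{\deg P}}\Bigr)^{-s}, \]
where the primes are ordered by degree, $\omega(P)$ is the number of roots of $F$ modulo $P$ if $P\nmid M$, and $\omega(P)=0$ if $P\mid M$.

\begin{theorem}\label{thm:main}
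With this notation, the following hold as $N\to\infty$, uniformly in the box.
\begin{enumerate}
\item (Theorem~\ref{thm:chebotarev}) For each $a$, let $G_a$ be the group of a finite Galois extension of $L_a$. Suppose that all irreducible characters of the $G_a$ have degree at most $r$. Put $\kappa=\max(n^2,r)$, and assume $q\ge(200nr)^{24n(n+1)\kappa}$. If $M$ is sufficiently divisible and $h$ is sufficiently large, then the classes $\Frob_{\mathfrak p_a(f)}$, $f\in\mathcal P$, lie in a single coset of $[G_a,G_a]$. For any conjugacy classes $\mathcal C_a$ in these cosets,
\[ \#\{f\in\mathcal P:\Frob_{\mathfrak p_a(f)}\in\mathcal C_a\text{ for all }a\}
=\frac{\mathfrak S\,q^N}{k_1\cdots k_s}\prod_a\frac{|\mathcal C_a|}{|[G_a,G_a]|}+O\bigl(q^{N-N/(24n\kappa)}\bigr), \]
and $\mathfrak S>0$.
\item (Corollary~\ref{cor:satotate}) For each $a$, let $E_a$ be a non-isotrivial elliptic curve over $L_a$, and let $\vartheta_a(f)$ be its Frobenius angle at $\mathfrak p_a(f)$. Assume $q\ge(200nr)^{24n^3(n+1)}$ and that $M$ is sufficiently divisible. Then every polynomial of degree less than $r$ in each $\cos\vartheta_a(f)$ has an average over $\mathcal P$ that tends to its integral against the product of the Sato--Tate measures.
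\end{enumerate}
\end{theorem}

The extensions may be wildly ramified and may enlarge the constant field. The bound on $q$ involves neither their conductors nor the coefficients of $F$. It does grow with $r$, so part (2) falls short of the full Sato--Tate law for one fixed $q$. When all $G_a$ are trivial, part (1) is the Bateman--Horn formula. We need that case for the main term and prove it along the way, but our concern is the characters of degree greater than one.

The key intermediate result is Theorem~\ref{thm:vanishing}. Let $Z$ be the $N$-dimensional affine variety that parametrizes a polynomial $f$ in the box together with an ordering of the roots of each $F_a(f)$. Attach a local system to every root. We show that the tensor product of these local systems has no compactly supported cohomology in a range of top degrees of length proportional to $N$, provided that many roots carry the same irreducible local system of rank at least two. The underlying reason is that an irreducible external square $E\boxtimes E$ with $\dim E\ge2$ consists neither of symmetric nor of alternating tensors, whereas the collision of two roots forces a class of extreme degree to be one or the other.

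Several ingredients come from earlier work. Spaces of ordered roots, vanishing cycles and Artin's vanishing theorem are applied to sums over $\Fq[T]$ by Hast and Matei \cite{HM} and by Sawin \cite{SawinShort}. Combining a linear range of cohomological control with exponential bounds on Betti numbers is the strategy of Ellenberg, Venkatesh and Westerland \cite{EVW}. The analysis of nearby cycles at colliding points through a local product model and the K\"unneth formula appears in the work of Gaitsgory \cite{Gaitsgory} and Salmon \cite[Section~4]{Salmon}. Our bound on Betti numbers adapts methods of Katz \cite{Katz} and of Sawin, Forey, Fres\'an and Kowalski \cite{QST}. Characteristic cycles of symmetric powers of sheaves on curves were computed by Sawin in \cite{SawinSup}.

Section~\ref{sec:roots} introduces $Z$ and its boundary. Section~\ref{sec:nearby} shows that each collision at the boundary raises the cohomological degree of anti-invariant classes, and Section~\ref{sec:vanishing} deduces the vanishing theorem. Section~\ref{sec:betti} bounds the Betti numbers. The arithmetic results are proved in Section~\ref{sec:consequences}.

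\section{Spaces of ordered roots}\label{sec:roots}

Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\cong\mathbb C$. Until Section~\ref{sec:consequences} we work over $\Fbar$ and omit Tate twists. We always take $N$ large. We use three facts about the perverse $t$-structure \cite[4.1.2, 4.1.10, 4.2.4]{BBD}. Let $\sK\in\pD^{\ge b}(W)$.
\begin{itemize}
\item[(P1)] If $W$ is affine, then $H^m_c(W,\sK)=0$ for $m<b$.
\item[(P2)] The restriction of $\sK$ to a closed subscheme defined locally by one equation lies in $\pD^{\ge b-1}$.
\item[(P3)] If $\rho\colon W\to W'$ has fibers of dimension at most $d$, then $R\rho_*\sK\in\pD^{\ge b-d}$.
\end{itemize}

Let $U\subset\Aff^1$ be the complement of the zeros of $M$, and put $\Gamma_a=\Spec\mathcal O(U)[X]/(F_a)$. The disjoint union $\Gamma=\coprod_a\Gamma_a$ is finite \'etale of degree $n$ over $U$. The function $\theta=(X-f_0)/M$ takes distinct values at the points of each fiber of $\Gamma\to U$.

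Let $V=H^0(\PP^1,\mathcal O(N-1))$ be the space of polynomials of degree less than $N$. For $g\in V$ and $f=f_0+Mg$, let $D_a(g)$ be the divisor of $g-\theta$ on $\Gamma_a$. Since $F_a(f)$ is prime to $M$, this divisor projects isomorphically onto the zero scheme of $F_a(f)$ in $\Aff^1$. In particular it has degree $k_a$, and its subdivisors correspond to the monic divisors of $F_a(f)$. Choose disjoint index sets $I_a$ of size $k_a$, with union $I$ of size $k$, and put
\[ Z=\Bigl\{(g,(P_i)_{i\in I}) : \sum_{i\in I_a}P_i=D_a(g)\text{ for all }a\Bigr\}. \]
This is finite and flat over $V$, so it is affine of pure dimension $N$.

\begin{definition}
A type $\tau$ assigns to each $i\in I_a$ a connected component $C_i$ of $\Gamma_a$ and a lisse sheaf $\sF_i$ on $C_i$. We let $Z_\tau\subset Z$ be the open and closed subset where $P_i\in C_i$ for all $i$. For $J\subset I$ we put $\sL_J=\bigotimes_{i\notin J}P_i^*\sF_i$ on $Z_\tau$, and we write $\sL=\sL_\varnothing$.
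\end{definition}

Fix a type. Let $\overline C_i$ be the smooth compactification of $C_i$, and write $y_i\in\PP^1$ for the image of $P_i\in\overline C_i$. Embed $V$ in $\PP^N=\{[g:c]\}$ as the locus $c\neq0$. Let $\overline Z$ be the closure of $Z_\tau$ in $\PP^N\times\prod_i\overline C_i$, and let $Y\subset\overline Z$ be the locus $c=0$. Its complement is $Z_\tau$, because $Z_\tau$ is finite over $V$. The integer $e=k-n(N-1)$ does not depend on $N$.

\begin{lemma}\label{lem:boundary}
The map $\overline Z\to\PP^N$ is finite. There is a fixed effective divisor $\Delta_0$ of degree $e$ on $\PP^1$ such that at every point of $Y$,
\begin{equation}\label{eq:divisors}
\sum_{i\in I}y_i=n\dv_{\PP^1}(g)+\Delta_0,\qquad \sum_{i:\,P_i\in\Gamma}P_i=\dv_\Gamma(g).
\end{equation}
Here $\dv_{\PP^1}(g)$ has degree $N-1$.
\end{lemma}

\begin{proof}
The expression $c^nF(f_0+Mg/c)$ is polynomial in $(g,c)$. It defines a nonzero section of $\mathcal O(k)$ for every $(g,c)\ne0$, since at $c=0$ it is $M^ng^n$ times the leading coefficient of $F$. Its divisor is $\sum y_i$ on $Z_\tau$, and hence on $\overline Z$. This proves finiteness and the first identity. The second is the specialization of the identity $\sum P_i=\dv_\Gamma(g-c\theta)$, which holds for $c\ne0$.
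\end{proof}

Let $\jmath\colon Z_\tau\to\overline Z$ be the inclusion, and let $\mathbb D$ be Verdier duality. Define
\[ \sK_J=(\mathbb D\sL_J)[-2N],\qquad \sG_J=(R\jmath_*\sK_J)|_Y. \]
Then $\sK_J\in\pD^{\ge N}$, so $\sG_J\in\pD^{\ge N-1}$ by (P3) and (P2). The cohomology sheaves of both complexes lie in degrees $\ge0$. By (P1) and the sequence $H^m_c(Z_\tau,\sK_\varnothing)\to H^m(Z_\tau,\sK_\varnothing)\to H^m(Y,\sG_\varnothing)$, we have
\begin{equation}\label{eq:link}
H^{2N-m}_c(Z_\tau,\sL)^\vee=H^m(Z_\tau,\sK_\varnothing)\hookrightarrow H^m(Y,\sG_\varnothing)\qquad(m<N).
\end{equation}
The next lemma lets us prescribe roots without losing cohomology classes.

\begin{lemma}\label{lem:lefschetz}
Let $Y'\subset Y$ be closed and let $\sG\in\pD^{\ge N-1-b}(Y')$.
\begin{enumerate}
\item For $x\in U$, restriction to $Y'\cap\{g(x)=0\}$ is injective on $H^m(Y',\sG)$ if $m<N-1-b$.
\item Let $I_0\subset I$ satisfy $C_i=C$ for all $i\in I_0$, and let $P\in C$. Restriction to $Y'\cap\bigcup_{i\in I_0}\{P_i=P\}$ is injective on $H^m(Y',\sG)$ if $m<(|I_0|-e)/n-b$.
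\end{enumerate}
In both cases the restricted complex lies in $\pD^{\ge N-2-b}$.
\end{lemma}

\begin{proof}
In (1) the complement is affine, so (P1) applies. For (2), consider the proper map $\rho\colon Y'\to\overline C^{I_0}$. By \eqref{eq:divisors}, along a fiber of $\rho$ the divisor of $g$ contains a fixed divisor of degree at least $(|I_0|-e)/n$. The fibers therefore have dimension at most $N-1-(|I_0|-e)/n$. Apply (P3) to $\rho$, and then (P1) on the affine variety $(\overline C\setminus\{P\})^{I_0}$. The last assertion is (P2).
\end{proof}

\section{Nearby cycles along the boundary}\label{sec:nearby}

We construct a local model for a subset of the roots. For $K\subset I$ with $|K|\le N$, put
\[ \cX_K=V\times\Aff^1\times\prod_{i\in K}\overline C_i, \]
with coordinates $(g,c,(P_i))$. Let $\cM_K$ be the vector bundle over $\Aff^1\times\prod_{i\in K}\overline C_i$ whose fiber consists of the sections $v$ of $\mathcal O(N-1)$ on the divisor $\sum_{i\in K}y_i$. Restriction of $g$ defines a map $\varphi_K\colon\cX_K\to\cM_K$. It is a surjection of vector bundles, hence smooth, because $H^1(\PP^1,\mathcal O(N-1-|K|))=0$.

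Let $\cM_K^\circ\subset\cM_K$ be the reduced locally closed subscheme where $c\ne0$, all $P_i$ lie in $C_i$, and $v-c\theta$ vanishes on $\sum_{i\in K}P_i$. Let $\cX_K^\circ$ be its preimage in $\cX_K$. Since $\theta$ separates the fibers of $\Gamma\to U$, the last condition forces $\sum P_i\to\sum y_i$ to be an isomorphism, and it then determines $v$. Thus $\cM_K^\circ$ is isomorphic to an open subset of $\mathbb G_m\times\prod_{i\in K}C_i$. It follows that $\cX_K^\circ$ is smooth over $\mathbb G_m$ of relative dimension $N$.

Let $S$ be the strict henselization of the $c$-line at $0$, with geometric generic point $\bar\eta$. For a closed point $x\in\cX_K$ with $c=0$, the \emph{Milnor fiber} of $\cX_K^\circ$ at $x$ is the preimage of $\cX_K^\circ$ in $(\cX_K)_{(x)}\times_S\bar\eta$. We use the same term for $\cM_K^\circ$.

\begin{lemma}\label{lem:components}
Let $x\in\cX_K$ be a closed point with $c=0$, $g\ne0$ and all $P_i\in\Gamma$. Suppose that $P_i=P_j$ for two indices $i\neq j$ in $K$. Then the transposition $(i\,j)$ preserves every connected component of the Milnor fiber of $\cX_K^\circ$ at $x$.
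\end{lemma}

\begin{proof}
Let $W$ be the closure of $\cX_K^\circ$. We may assume $x\in W$. The scheme $W$ is flat over the $c$-line and has pure dimension $N+1$. Near $x$ it satisfies $\sum_{K}P_i\le\dv_\Gamma(g-c\theta)$, so it is quasi-finite over $V\times\Aff^1$ there. The locus $\{c=0,\ P_i=P_j\}$ maps to the set of $g$ with a multiple root. Its dimension near $x$ is therefore at most $N-1$.

The Milnor fiber has finitely many connected components, by the constructibility of nearby cycles. They are all defined over some finite extension $S'$ of the trait $S$. The scheme $W_{(x)}\times_SS'$ is local, flat over $S'$, and of pure dimension $N+1$. Let $W'$ be any of its irreducible components. The function $y_i-y_j$ vanishes at the closed point, and it cuts out the locus $P_i=P_j$ because $\Gamma\to U$ is \'etale. By Krull's theorem this locus has dimension at least $N$ in $W'$. Hence it meets the generic fiber of $W'$. So every connected component of the Milnor fiber contains a point fixed by $(i\,j)$.
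\end{proof}

For $y\in Y$, let $K(y)\subset I$ be the set of $i$ for which $y_i$ is \emph{not} a simple root of $g$ lying in $U$.

\begin{proposition}\label{prop:local}
Let $y\in Y$ be a closed point with $|K(y)|\le N$. Let $\{i_l,j_l\}$, $1\le l\le d$, be pairs in $J$ such that $P_{i_l}=P_{j_l}$ lies over $x_l\in U$, where the $x_l$ are distinct. Then the part of the stalk $(\sG_J)_y$ on which each $(i_l\,j_l)$ acts by $-1$ has cohomology only in degrees $\ge d$.
\end{proposition}

\begin{proof}
Pull back to the $\mathbb G_m$-torsor $\widetilde Z\to\overline Z$ on which $g$ and $c$ are functions, and lift $y$ to $\tilde y$. The stalk of $\sG_J$ is obtained from the stalk at $\tilde y$ of the nearby cycles of $\sK_J$ along $c$ by taking derived inertia invariants. This operation preserves lower bounds on degrees and commutes with the transpositions. It therefore suffices to prove the assertion for the nearby cycles.

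Put $K=K(y)$, and let $x\in\cX_K$ be the image of $\tilde y$. By \eqref{eq:divisors}, the points $P_i$ with $i\notin K$ are distinct simple zeros of $g$ on $\Gamma$. By Hensel's lemma each extends uniquely to a zero of $g-c\theta$ over $(\cX_K)_{(x)}$. Adjoin these zeros to a point of $\cX_K^\circ$. On $\Gamma_a$ we obtain a subdivisor of degree $k_a$ of $D_a(g/c)$, which must be the whole divisor. Hence the Milnor fibers of $\widetilde Z$ at $\tilde y$ and of $\cX_K^\circ$ at $x$ agree up to nilpotents. As $\cX_K^\circ$ is smooth over $\mathbb G_m$, the complex $\sK_J$ becomes $\sL_J^\vee$ there. The factors of $\sL_J^\vee$ with $i\notin K$ are constant, and we discard them.

Write $K=K_0\sqcup K_1\sqcup\dots\sqcup K_d$, where $K_l=\{i:y_i=x_l\}$ for $l\ge1$. These sets do lie in $K$, since $x_l$ is a multiple root of $g$ by \eqref{eq:divisors}. The divisors $\sum_{i\in K_l}y_i$ are disjoint. So, near $\varphi_K(x)$, the pair $(\cM_K,\cM_K^\circ)$ is the fiber product of the pairs $(\cM_{K_l},\cM_{K_l}^\circ)$ over the $c$-line, and our sheaf is an external product. Direct images over a field commute with external products \cite[Th.~finitude]{SGA}, and so do nearby cycles, by Gabber's theorem \cite[4.7]{Illusie}. Together with smooth base change along $\varphi_K$, this identifies the stalk of nearby cycles with
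\[ \Psi_0\otimes\Psi_1\otimes\dots\otimes\Psi_d, \]
where $\Psi_l$ is the cohomology of the Milnor fiber of $\cM_{K_l}^\circ$ with coefficients in $\bigotimes_{i\in K_l\setminus J}P_i^*\sF_i^\vee$.

Each $\Psi_l$ lies in degrees $\ge0$, and $(i_l\,j_l)$ acts only on $\Psi_l$. For $l\ge1$ the coefficient sheaf is lisse near the point, so it is constant on the Milnor fiber. The transposition acts trivially on it because $i_l,j_l\in J$. By Lemma~\ref{lem:components} and smooth base change along $\varphi_{K_l}$, the transposition acts trivially on $H^0(\Psi_l)$. Thus the anti-invariant part of $\Psi_l$ lies in degrees $\ge1$, and the proposition follows.
\end{proof}

\section{Vanishing of cohomology via collisions of roots}\label{sec:vanishing}

\begin{theorem}\label{thm:vanishing}
Let $I',I''\subset I$ be equal or disjoint subsets, each of size at least $k_0$, with $C_i=C$ for all $i\in I'\cup I''$. Suppose that $\sF_i=\sF'$ on $I'$ and $\sF_i=\sF''$ on $I''$, where $\sF'$ and $\sF''$ are irreducible. Let $m\ge0$ satisfy
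\[ e+2n(3m+2)\le\min(N,k_0). \]
\begin{enumerate}
\item If $\sF'$ has rank at least $2$, or if $\sF'\not\cong\sF''$, then $H_c^{2N-m}(Z_\tau,\sL)=0$.
\item If $I'=I''$ and $\sF'$ has rank $1$, then the sign character of the symmetric group of $I'$ does not occur in $H_c^{2N-m}(Z_\tau,\sL)$.
\end{enumerate}
\end{theorem}

The proof is an induction in which some roots have already been prescribed.

\begin{definition}
A marking $w$ consists of a subset $J\subset I'\cup I''$, points $z_i\in C$ for $i\in J$, and $d\ge0$ disjoint pairs $\{i,j\}\subset J$ with $z_i=z_j$, such that different pairs lie over different points of $U$. We put
\[ Y_w=Y\cap\{P_i=z_i\text{ for all }i\in J\}. \]
Let $\Sigma_w$ be the group generated by the $d$ transpositions and, in case (2), by the permutations of $I'\setminus J$. Let $H^m(w)$ be the part of $H^m(Y_w,\sG_J)$ on which $\Sigma_w$ acts by the sign character.
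\end{definition}

By (P2), $\sG_J|_{Y_w}$ lies in $\pD^{\ge N-1-|J|}$. We first show that vanishing after a collision of two roots forces vanishing when those roots are in general position.

\begin{lemma}\label{lem:pair}
Let $w$ be a marking, and let $i\in I'\setminus J$ and $j\in I''\setminus J$ be distinct. Form a marking $w'$ by adding the pair $\{i,j\}$ at a point $z\in C$ that lies over a new point of $U$. If $H^m(w')=0$, then every $\alpha\in H^m(w)$ restricts to zero on $Y_w\cap\{P_i=P,\ P_j=P'\}$ for general $(P,P')\in C\times C$.
\end{lemma}

\begin{proof}
Let $\rho=(P_i,P_j)\colon Y_w\to\overline C\times\overline C$, and let $\Sigma'\subset\Sigma_w$ be the subgroup fixing $i$ and $j$. Let $\sH$ be the restriction to $C\times C$ of the $\Sigma'$-sign part of $R^m\rho_*\sG_{J\cup\{i,j\}}$. This sheaf is equivariant for the exchange of the two factors. By proper base change, the anti-invariant part of $\sH_{(z,z)}$ is $H^m(w')=0$.

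Put $\sF=\sF'$ if $I'=I''$, and $\sF=\sF'\oplus\sF''$ otherwise. Replacing both $\sF_i$ and $\sF_j$ by $\sF$ in the definition of $\sG_J$ gives a complex on which $(i\,j)$ acts, and which contains $\sG_J$ as a direct summand. In its cohomology, decompose $\alpha=\alpha^++\alpha^-$ into eigenvectors of $(i\,j)$. By the projection formula, $\alpha^\pm$ defines a section of $(\sF^\vee\boxtimes\sF^\vee)\otimes\sH$ over $C\times C$. Put $E=\sF_z^\vee$, and write $(E\otimes E)^\pm$ for the symmetric and the alternating tensors. Since the exchange acts trivially on $\sH_{(z,z)}$, the germ of $\alpha^\pm$ at $(z,z)$ lies in $(E\otimes E)^\pm\otimes\sH_{(z,z)}$.

Choose a geometric generic point $\xi$ of $C\times C$ specializing to $(z,z)$. The germ of $\alpha^\pm$ at $\xi$ is the image of its germ at $(z,z)$, so it lies in $(E\otimes E)^\pm\otimes\sH_\xi$. In case (2) we have $\alpha=\alpha^-$ and $(E\otimes E)^-=0$, so the generic germ of $\alpha$ is zero.

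In case (1), let $W^\pm\subset(E\otimes E)^\pm$ be the smallest subspace such that the generic germ of $\alpha^\pm$ lies in $W^\pm\otimes\sH_\xi$. The germ is invariant under the absolute Galois group of the function field of $C\times C$. If $G\subset\GL(E)$ is the monodromy group of $\sF^\vee$, that Galois group surjects onto $G\times G$. Hence $W^\pm$ is stable under $G\times G$. For $v\in W^\pm$ and $\gamma\in G$, exchanging the factors in $(\gamma\otimes1)v\in W^\pm$ gives
\[ (\gamma\otimes1)v=(1\otimes\gamma)v. \]
Let $E'$ and $E''$ be the stalks of the duals of $\sF'$ and $\sF''$. The representation $E'\otimes E''$ of $G\times G$ is irreducible. If $W^\pm$ had nonzero projection to it, then $\gamma\otimes1=1\otimes\gamma$ would hold on all of $E'\otimes E''$. Then $G$ would act on $E'$ and $E''$ by the same scalar character, contrary to the hypothesis. Both projections are therefore zero. The generic germ of $\alpha$ lies in $E'\otimes E''\otimes\sH_\xi$, so it is zero in this case too.

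The section defined by $\alpha$ thus vanishes on a dense open set, and we conclude by proper base change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Let $b$ be a positive integer with $e+2nb\le\min(N,k_0)$. We claim that, for every integer $m$ and every marking $w$,
\begin{equation}\label{eq:claim}
H^m(w)=0\quad\text{if}\quad m+|J|+2\max(m-d+1,0)\le b.
\end{equation}
The theorem follows from \eqref{eq:link} by taking the empty marking and $b=3m+2$. The claim is clear for $m<0$. For $m\geq 0$ we prove it directly when $m<d$, and then by induction on $m-d$.

Suppose that $0\le m<d$. Put $u=N-1-|J|-m$, and require $g$ to vanish at $u$ distinct points of $U$. By Lemma~\ref{lem:lefschetz}(1), applied $u$ times, restriction to the resulting subset $Y'\subset Y_w$ is injective on $H^m$. At a point $y\in Y'$, at least $2u-(N-1)$ of these roots of $g$ are simple. By \eqref{eq:divisors} each simple root accounts for $n$ indices, so
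\[ |K(y)|\le k-n(2u-N+1)=e+2n(m+|J|)\le N. \]
The $d$ transpositions fix $Y'$ pointwise. By Proposition~\ref{prop:local}, the part of $\sG_J|_{Y'}$ that is anti-invariant under all of them has cohomology sheaves only in degrees $\ge d$. Hence $H^m(w)=0$.

Now suppose that $m\ge d$, so that $m+|J|+2\le b$, and let $\alpha\in H^m(w)$. Adding a pair to $w$ increases $|J|$ by $2$ and $d$ by $1$. This preserves the inequality in \eqref{eq:claim} and decreases $m-d$. By induction, Lemma~\ref{lem:pair} applies to all $i$ and $j$. Choose $P\ne P'$ general enough for all of them, and put
\[ D=\bigcup_{i\in I'\setminus J}\{P_i=P\},\qquad D'=\bigcup_{j\in I''\setminus J}\{P_j=P'\},\qquad Y'=Y_w\cap D\cap D'. \]
We have $(k_0-|J|-e)/n\ge2b-|J|\ge b>m+|J|+1$. Two applications of Lemma~\ref{lem:lefschetz}(2) show that restriction to $Y'$ is injective on $H^m(w)$.

Take the Mayer--Vietoris resolutions of the constant sheaves on $D$ and on $D'$ for the displayed closed coverings, and tensor them with each other and with $\sG_J|_{Y_w}$. This gives a $\Sigma_w$-equivariant spectral sequence
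\[ E_1^{t,m'}=\bigoplus_{|A|+|B|=t+2}H^{m'}(Y_{w(A,B)},\sG_J)\ \Longrightarrow\ H^{t+m'}(Y',\sG_J). \]
Here $A\subset I'\setminus J$ and $B\subset I''\setminus J$ are nonempty and disjoint. The marking $w(A,B)$ extends $w$ by placing $A$ at $P$ and $B$ at $P'$, with no new pairs. On $Y_{w(A,B)}$ the complex $\sG_J$ is a direct sum of copies of $\sG_{J\cup A\cup B}$. So each component of an element of the sign part of $E_1^{t,m-t}$ lies in a sum of copies of $H^{m-t}(w(A,B))$. For $t\ge1$ these groups vanish by induction, since
\[ (m-t)+(|J|+t+2)+2\max(m-t-d+1,0)\le m+|J|+2(m-d+1)\le b. \]
The sign part of $H^m(Y',\sG_J)$ therefore injects into $E_1^{0,m}$. The image of $\alpha$ in $E_1^{0,m}$ is zero by the choice of $P$ and $P'$. Hence $\alpha=0$.
\end{proof}

\section{Betti numbers of symmetric powers}\label{sec:betti}

We need an exponential bound for Betti numbers whose base does not depend on ramification. Write $B(W,\sK)=\sum_i\dim H^i(W,\sK)$. Let $X$ be a projective variety with a very ample line bundle $H$, and let $X_j$ be the intersection of $j$ general members of $|H|$. For $\sK\in D^b_c(X)$ put $\beta_j(\sK)=B(X_j,\sK)$ and $\chi_j(\sK)=\chi(X_j,\sK)$.

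\begin{lemma}\label{lem:sections}
\begin{enumerate}
\item If $\sK$ is a shift of a perverse sheaf, then $\beta_j(\sK)\le|\chi_j(\sK)|+4\beta_{j+1}(\sK)$.
\item Let $\sK$ be arbitrary, with $\beta_j(\sK)\le2^{-j}A$ for all $j$. Let $W$ be the zero locus of any section of $H$, and regard $\sK|_W$ as a complex on $X$. Then $\beta_j(\sK|_W)\le2^{-j}\cdot4A$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By generic base change, restriction to a general member of $|H|$ commutes with duality and preserves perversity, up to shifts. Normalize $\sK|_{X_j}$ to be perverse. By (P1) its cohomology in negative degrees injects into the cohomology of $X_{j+1}$, so it has total dimension at most $\beta_{j+1}$. By duality the same bound holds in positive degrees. The dimension in degree zero is then at most $|\chi_j|+2\beta_{j+1}$.

(2) Let $R\in D^b_c(\PP^1)$, and let $\varrho$ be the sum of the generic ranks of its cohomology sheaves. A stalk of $\mathcal H^iR$ has dimension at most the generic rank plus $h^0(\PP^1,\mathcal H^iR)$, because sections with finite support are global sections. In the hypercohomology spectral sequence, the only differential leaving $H^0(\PP^1,\mathcal H^iR)$ goes to $H^2(\PP^1,\mathcal H^{i-1}R)$, whose dimension is at most the generic rank of $\mathcal H^{i-1}R$. So every stalk of $R$ has total dimension at most $B(\PP^1,R)+2\varrho$.

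We may assume that the section is nonzero. Put $b_j=\beta_j(\sK|_W)$. Apply the preceding inequality to the direct image of $\sK$ from the total space of the pencil on $X_j$ spanned by $W$ and a general member of $|H|$. This total space maps to $X_j$ isomorphically away from $W\cap X_{j+1}$, and with fibers $\PP^1$ over it. Its total Betti number is thus at most $\beta_j(\sK)+b_{j+1}$. Also $\varrho=\beta_{j+1}(\sK)$. Hence
\[ b_j\le b_{j+1}+\beta_j(\sK)+2\beta_{j+1}(\sK)\le b_{j+1}+2^{1-j}A. \]
Since $b_j=0$ for $j>\dim X$, the result follows.
\end{proof}

We compute the $\chi_j$ with characteristic cycles. For a complex $\sK$ on a smooth variety $X$, Beilinson \cite{Beilinson} and Saito \cite{Saito} define a conical singular support in $T^*X$ of dimension $\dim X$, and a cycle $\CC(\sK)$ on it. For $\Ql$-coefficients one reduces a lattice modulo $\ell$; see \cite[Section~2]{QST}. We use the following properties.
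\begin{itemize}
\item[(C1)] $\CC$ is additive, effective for perverse sheaves, and compatible with direct image under closed immersions. Near a point it depends only on the restriction to the strict henselization, since it is characterized by the Milnor formula \cite[Section~5]{Saito}.
\item[(C2)] $\CC$ and the singular support are compatible with external products \cite[Theorem~2.2]{SaitoProduct}.
\item[(C3)] For $\rho$ proper, a covector in the singular support of $R\rho_*\sK$ pulls back to the singular support of $\sK$ at some point of the fiber \cite[Lemma~2.2]{Beilinson}.
\item[(C4)] For $X$ projective, $\CC(\sK)$ determines every $\chi_j(\sK)$. This is the pullback formula together with the index formula \cite[Theorems~7.6 and~7.13]{Saito}.
\end{itemize}
In (C4) we use that a general $X_j$ is properly transversal to any given closed conical subset of $T^*X$ of dimension $\dim X$. Indeed, a dimension count shows that no nonzero conormal vector of $X_j$ lies in that subset, and that its components meet the preimage of $X_j$ properly.

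Let $\sE$ be the extension by zero to $\PP^1$ of a lisse sheaf of rank $r\ge1$ on the complement of a finite set $\Sigma$. On $\Sym^j\PP^1=\PP^j$, let $\mathsf T^j_+\sE$ and $\mathsf T^j_-\sE$ be the invariant part and the sign part of the direct image of $\sE^{\boxtimes j}$. Both become perverse after the shift $[j]$. Direct image under addition of divisors makes $\prod_jK_0(\Sym^j\PP^1)$ a ring. Let $\zeta$ be the sum of the classes of the constant sheaves, and let $\delta_\Delta$ be the class of the skyscraper sheaf at a divisor $\Delta$. The relation between complete and elementary symmetric functions, read in the representation rings of the symmetric groups, gives
\[ \sum_j(\pm1)^j[\mathsf T^j_\pm\Ql^{\,r}]=\zeta^{\pm r}. \]

\begin{lemma}\label{lem:cycle}
Fix a sign. There are integers $b_\Delta$, indexed by the effective divisors supported on $\Sigma$, such that $\sum_j(\pm1)^j[\mathsf T_\pm^j\sE]$ and $\bigl(\sum_\Delta b_\Delta\delta_\Delta\bigr)\zeta^{\pm r}$ have the same characteristic cycle in each degree. Moreover
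\[ \sum_\Delta b_\Delta u^{\deg\Delta}=(1-u)^{\pm(2r-\chi(\PP^1,\sE))}. \]
\end{lemma}

\begin{proof}
A covector at $D\in\Sym^j\PP^1$ is a section of $\Omega^1_{\PP^1}$ on $D$, and its pullback to $(\PP^1)^j$ is its list of values at the points of $D$. By (C1)--(C3), $\CC(\mathsf T_\pm^j\sE)$ is supported on the set $\Omega_j$ of covectors that vanish at every point of $D$ outside $\Sigma$. Stratify $\Sym^j\PP^1$ by the part $\Delta$ of $D$ supported on $\Sigma$ and by the multiplicities of $D-\Delta$. If $D-\Delta$ has $i$ distinct points, then the stratum has dimension $i$, and $\Omega_j$ is a vector bundle of rank $j-i$ over it. So $\Omega_j$ is a finite union of irreducible pieces of dimension $j$, and it suffices to compare multiplicities along these.

Along the strata belonging to $\Delta$, the addition map from $\Sym^{\deg\Delta}\PP^1\times\Sym^{j-\deg\Delta}\PP^1$ is \'etale, and it identifies our sheaf with $\mathsf T_\pm^{\deg\Delta}\sE\boxtimes\mathsf T_\pm^{j-\deg\Delta}\sE$. On strict henselizations the second factor is isomorphic to $\mathsf T_\pm^{j-\deg\Delta}\Ql^{\,r}$. Let $(\pm1)^{\deg\Delta}b_\Delta$ be the multiplicity of the cotangent fiber at $\Delta$ in $\CC(\mathsf T_\pm^{\deg\Delta}\sE)$. By (C1) and (C2), the multiplicities of $(\pm1)^j\CC(\mathsf T_\pm^j\sE)$ along these pieces are those of $b_\Delta\delta_\Delta\zeta^{\pm r}$. The latter class has no components belonging to another $\Delta$, because the generic point of each component of $\CC(\zeta^{\pm r})$ lies over a divisor disjoint from $\Sigma$. This proves the first assertion.

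For the second, take Euler characteristics. By the K\"unneth formula the two classes give the series $(1-u)^{\mp\chi(\PP^1,\sE)}$ and $(1-u)^{\mp2r}\sum b_\Delta u^{\deg\Delta}$. These agree by (C4).
\end{proof}

\begin{proposition}\label{prop:betti}
Let $\sE_1,\dots,\sE_t$ be sheaves as above, of ranks $r_1,\dots,r_t$. On $X=\prod_a\PP^{j_a}$ let $\sK=\boxtimes_a\mathsf T^{j_a}_{\pm}\sE_a$, with arbitrary signs. Let $H=\mathcal O(d_1,\dots,d_t)$ with all $d_a\ge1$. Put $R=\sum_ad_ar_a$ and $\mathfrak c=\sum_a|\chi(\PP^1,\sE_a)|$. If $W\subset X$ is the common zero locus of $b$ sections of $H$, then
\[ B(W,\sK)\le2^{1+\mathfrak c}\,4^b\,(10R)^{\dim X}. \]
\end{proposition}

\begin{proof}
By (C2), (C4) and Lemma~\ref{lem:cycle}, to compute $\chi_j(\sK)$ up to sign we may replace each factor by the corresponding term of $(\sum b_\Delta\delta_\Delta)\zeta^{\pm r_a}$. After expansion, $\sK$ is replaced by an integer combination of sheaves $\varphi_*\Ql$. Here $\varphi\colon X'\to X$ is a product of addition maps translated by fixed divisors, and $X'$ is a product of projective spaces. The covectors killed by $\varphi$ lie in $\prod_a\Omega_{j_a}$, so $\varphi^{-1}(X_j)$ is smooth of codimension $j$. Its Euler characteristic is the degree of $(H/(1+H))^j\cap\varphi_*(c(TX')\cap[X'])$.

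To record these classes, encode the class of a linear $\PP^i\subset\Sym^j\PP^1$ as $u^jz^i/i!$. Direct image under addition becomes multiplication of series. The element $\delta_\Delta$ gives $u^{\deg\Delta}$, and $\zeta$ gives
\[ \sum_{i,j}\binom{j+1}{i+1}u^j\frac{z^i}{i!}=(1-u)^{-2}\exp\Bigl(\frac{zu}{1-u}\Bigr). \]
So the $a$th factor gives the coefficient of $u^{j_a}$ in
\[ (1-u)^{\mp\chi(\PP^1,\sE_a)}\exp\Bigl(\pm\frac{r_azu}{1-u}\Bigr). \]
Write this class as $\sum_ic_{a,i}[\PP^i]$. Then $|c_{a,i}|$ is at most $r_a^i$ times the coefficient of $u^{j_a-i}$ in $(1-u)^{-i-|\chi(\PP^1,\sE_a)|}$. Evaluating at $u=1/2$ gives $|c_{a,i}|\le r_a^i2^{j_a+|\chi(\PP^1,\sE_a)|}$. By the multinomial theorem, the degree of $H^l$ on the product of these classes is at most $2^{\dim X+\mathfrak c}R^l$ in absolute value. The coefficient of $H^l$ in $\sum_j(4H/(1-H))^j$ is at most $5^l$. Therefore
\[ \sum_j4^j|\chi_j(\sK)|\le2^{\dim X+\mathfrak c}\sum_{l\le\dim X}(5R)^l\le2^{1+\mathfrak c}(10R)^{\dim X}. \]
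By Lemma~\ref{lem:sections}(1), the left side bounds $2^j\beta_j(\sK)$ for every $j$. Now apply Lemma~\ref{lem:sections}(2) once for each equation of $W$.
\end{proof}

\section{Consequences about prime values and Frobenius classes}\label{sec:consequences}

We return to $\Fq$, over which $\Gamma_a$ is a connected curve with function field $L_a$. Let $\sF_a$ be a lisse sheaf on $\Gamma_a$, pure of weight $0$ and of rank at most $r$. Implied constants may depend on $q$, $F$, $M$, $h$ and the sheaves, but not on $N$ or the box.

\begin{theorem}\label{thm:traces}
Let $\kappa\ge n^2$, put $\delta=1/(24n\kappa)$, and assume $q\ge(200nr)^{24n(n+1)\kappa}$.
\begin{enumerate}
\item Suppose that one of the $\sF_a$ is irreducible of rank at least $2$, and that it has at most $\kappa$ isomorphism classes of irreducible constituents on each geometric component of $\Gamma_a$. Then
\[ \sum_{f\in\mathcal P}\prod_a\tr(\Frob_{\mathfrak p_a(f)}\mid\sF_a)\ll q^{(1-\delta)N}. \]
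\item We have $\mathfrak S>0$ and $|\mathcal P|=\mathfrak S\,q^N/(k_1\cdots k_s)+O(q^{(1-\delta)N})$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (2) take every $\sF_a$ constant of rank one. Let $\lambda_a$ and $\mu_a$ be the multiplicative functions on effective divisors of $\Gamma_a$ whose Euler factors are those of $L(\sF_a,u)$ and of $L(\sF_a,u)^{-1}$. Put $\Lambda_a(m\mathfrak p)=\deg\mathfrak p\cdot\tr(\Frob_{\mathfrak p}^m\mid\sF_a)$ for $m\geq1$, and let $\Lambda_a$ vanish on all other divisors. Logarithmic differentiation gives
\[ \Lambda_a(D)=-\sum_{D'\le D}\deg(D')\,\mu_a(D')\lambda_a(D-D'). \]
Hence
\begin{equation}\label{eq:expansion}
\sum_{g\in V(\Fq)}\prod_a\Lambda_a(D_a(g))=\sum_{\mathbf j}\Bigl(\prod_a(-j_a)\Bigr)S(\mathbf j),
\end{equation}
where $0\le j_a\le k_a$ and
\[ S(\mathbf j)=\sum_{g\in V(\Fq)}\prod_a\sum_{\substack{D'\le D_a(g)\\ \deg D'=j_a}}\mu_a(D')\lambda_a(D_a(g)-D'). \]

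\emph{Prime powers.} If $F_a(f)$ is a proper power, then $F_a(f)=v^2v'$ with $v,v'$ monic and $\deg v\ge k_a/3\geq N/3$. For each value of $\deg v$, the triples $(g,v,v')$ form a variety in at most $N+k$ variables, defined by equations of degree at most $3n$ and finite over $V$. Over $\Fbar$, each $g$ in its image satisfies $D_a(g)\ge2D'$ for some $D'$ of degree $\lfloor N/3\rfloor$. A given $D'$ determines $g$ modulo a polynomial of degree $2\lfloor N/3\rfloor$. So the variety has dimension at most $N-\lfloor N/3\rfloor$, and by B\'ezout's inequality it has at most $(3n)^{N+k}q^{N-\lfloor N/3\rfloor}$ rational points. The left side of \eqref{eq:expansion} therefore equals
\[ k_1\cdots k_s\sum_{f\in\mathcal P}\prod_a\tr(\Frob_{\mathfrak p_a(f)}\mid\sF_a)+O(q^{(1-\delta)N}). \]

\emph{The trace formula.} On $Z$ put $\sL=\bigotimes_a\bigotimes_{i\in I_a}P_i^*\sF_a$. Split each $I_a$ into subsets of sizes $j_a$ and $k_a-j_a$. Let $H^*_{\mathbf j}$ be the part of $H^*_c(Z_{\Fbar},\sL)$ that is alternating in each of the first subsets and symmetric in each of the second. The invariant and sign parts of the direct image of $\sF_a^{\boxtimes j}$ on $\Sym^j\Gamma_a$ have trace functions $\lambda_a$ and $(-1)^j\mu_a$. So $S(\mathbf j)$ is, up to sign, the alternating trace of Frobenius on $H^*_{\mathbf j}$. By Deligne \cite[3.3.4]{Weil2}, the eigenvalues on $H^i_{\mathbf j}$ have absolute value at most $q^{i/2}$.

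Let $\sE_a$ be the direct image of $\sF_a$ on $U$, extended by zero to $\PP^1$. It has rank at most $n_ar$, and $\sF_a$ is a direct summand of its pullback to $\Gamma_a$. Thus $H^*_{\mathbf j}$ is a direct summand of the cohomology in Proposition~\ref{prop:betti} for the following data. We take
\[ X=\PP^N\times\prod_a\bigl(\PP^{j_a}\times\PP^{k_a-j_a}\bigr),\qquad H=\mathcal O(n,1,\dots,1). \]
The first factor carries the constant sheaf on $V$ extended by zero, which is $\mathsf T_+^N$ of the constant sheaf on $\Aff^1$. The other factors carry $\mathsf T_-^{j_a}\sE_a$ and $\mathsf T_+^{k_a-j_a}\sE_a$. The external product vanishes outside the affine chart of tuples $(g,(v_a,v_a'))$ with $v_a,v_a'$ monic. We define $W$ by homogenizing the $k$ coefficient equations of $v_av_a'=F_a(f_0+Mg)$. Here $R\le3nr$ and $k=nN+O(1)$, so
\[ \dim H^*_{\mathbf j}\ll4^k(30nr)^{N+k}\ll(120nr)^{(n+1)N}. \]
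The assumption on $q$ says that $(200nr)^{(n+1)N}\le q^{\delta N}$. Consequently, for every fixed $A$,
\begin{equation}\label{eq:saving}
S(\mathbf j)\ll_A N^{-A}q^{(1-\delta)N},
\end{equation}
provided that Frobenius has trace zero on $H_{\mathbf j}^{2N-m}$ for all $m\le N/(6n\kappa)-O(1)$. This is the range given by Theorem~\ref{thm:vanishing} when $k_0\ge N/\kappa$.

\emph{Proof of (1).} Say that $\sF_1$ satisfies the hypothesis. It is geometrically semisimple. Let $\mathcal T$ be the set of pairs consisting of a geometric component of $\Gamma_1$ and an isomorphism class of constituents of $\sF_1$ on it. Then $|\mathcal T|\le n_1\kappa$, and Frobenius acts transitively on $\mathcal T$ by irreducibility. Either the constituents have rank at least $2$, or some component carries two non-isomorphic constituents. Indeed, otherwise geometric monodromy would be scalar, the arithmetic monodromy group would be abelian, and $\sF_1$ would have rank one.

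Decompose every factor $\sF_1$ of $\sL$ into the isotypic parts indexed by $\mathcal T$. This grades $H^*_{\mathbf j}$ by the number of indices of $I_1$ assigned to each element of $\mathcal T$. Frobenius permutes the graded pieces. Only the piece in which all these numbers equal $k_1/|\mathcal T|\ge N/\kappa$ can contribute to its trace. That piece is a summand of a direct sum of groups $H^*_c(Z_\tau,\sL)$, to each of which Theorem~\ref{thm:vanishing}(1) applies with $k_0\ge N/\kappa$. So \eqref{eq:saving} holds for all $\mathbf j$, and (1) follows from \eqref{eq:expansion}.

\emph{Proof of (2).} Suppose first that $j_a>N/s$ for some $a$. On each $Z_\tau$, at least $j_a/n_a\ge N/\kappa$ of the $j_a$ alternating indices lie on the same component of $\Gamma_a$. Theorem~\ref{thm:vanishing}(2) applies, and \eqref{eq:saving} holds.

If all $j_a\le N/s$, the conditions on $g$ in $S(\mathbf j)$ are congruences to a modulus of degree at most $N$. Hence $S(\mathbf j)=q^Nc(\mathbf j)$, where
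\[ \Theta(\mathbf u)=\sum_{\mathbf j}c(\mathbf j)\mathbf u^{\mathbf j}=\prod_{P\nmid M}\Bigl(1-\sum_a\omega_a(P)(u_a/q)^{\deg P}\Bigr) \]
and $\omega_a(P)$ is the number of roots of $F_a$ modulo $P$. Multiplying $\Theta$ by the zeta functions of the curves $\Gamma_a$ at $u_a/q$ gives an Euler product that converges absolutely for $|u_a|<q^{1/2}$. By Weil's theorem the inverses of these zeta functions are holomorphic in that region, and they vanish at $u_a=1$. So $\Theta=\Theta_1\prod_a(1-u_a)$ with $\Theta_1$ holomorphic there. It follows that $c(\mathbf j)\ll q^{-(j_1+\dots+j_s)/3}$, and that
\[ \sum_{\mathbf j\ge0}\Bigl(\prod_a(-j_a)\Bigr)c(\mathbf j)=\Theta_1(1,\dots,1). \]
Thus \eqref{eq:expansion} equals $\Theta_1(1,\dots,1)q^N+O(q^{(1-\delta)N})$.

Finally, for $0\le u<1$,
\[ \Theta_1(u,\dots,u)=\prod_P\bigl(1-\omega(P)(u/q)^{\deg P}\bigr)\bigl(1-(u/q)^{\deg P}\bigr)^{-s}. \]
All factors are positive on $[0,1]$, because $\omega(P)\le n<q$. By Weil's theorem the primes of degree $m$ contribute $(s-\gamma_m)u^m/m+O(q^{-m/2})$ to the logarithm, where $\gamma_m$ is the number of geometric components of $\Gamma$ fixed by $\Frob^m$. The sequence $\gamma_m$ is periodic with mean $s$. So the logarithm converges uniformly on $[0,1]$, and $\Theta_1(1,\dots,1)=\mathfrak S>0$.
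\end{proof}

\begin{theorem}\label{thm:chebotarev}
Let $G_a$, $r$, $\kappa$ and $q$ be as in Theorem~\ref{thm:main}(1). There are $M_0$ and $h_0$ such that the conclusions of that statement hold whenever $M_0\mid M$ and $h\ge h_0$.
\end{theorem}

\begin{proof}
Let $M_1$ be divisible by the leading coefficient and the discriminant of $F$, and by all finite primes below the places that ramify in the given extensions. We take $M_0$ to be a high power of $M_1$.

Let $f,f'\in\mathcal P$, and consider
\[ \phi=\frac{f-X}{f'-X}=1+\frac{f-f'}{f'-X}\in L_a^\times. \]
At the places above $M_1$, the valuations of $f'-X$ are bounded below in terms of $F$. They are also bounded above, because the norm of $f'-X$ is $F_a(f')$ divided by the leading coefficient of $F_a$, and $F_a(f')$ is prime to $M$. Since $M_0\mid f-f'$, the element $\phi$ is as close to $1$ as we wish at these places once $M_0$ is sufficiently divisible. At the places above infinity, $f'-X$ has the valuation of $f'$ for large $N$, and $\deg(f-f')<\deg f'-h$. So $\phi$ is close to $1$ there once $h$ is large. Its divisor is then $\mathfrak p_a(f)-\mathfrak p_a(f')$. By Artin reciprocity, the two Frobenius classes have the same image in $G_a/[G_a,G_a]$.

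Now write the indicator function of $\mathcal C_a$ as
\[ \frac{|\mathcal C_a|}{|G_a|}\sum_\psi\overline{\psi(\mathcal C_a)}\,\psi, \]
where $\psi$ runs over the irreducible characters of $G_a$. On the coset containing $\mathcal C_a$, the characters of degree one contribute the constant $|\mathcal C_a|/|[G_a,G_a]|$. Multiply these expansions over $a$ and sum over $\mathcal P$. The product of the constants gives the main term, by Theorem~\ref{thm:traces}(2). Every other term involves an irreducible character of degree between $2$ and $r$. The corresponding sheaf has at most $r\le\kappa$ constituents on each geometric component, so the term is bounded by Theorem~\ref{thm:traces}(1).
\end{proof}

For example, let $0\ne h_1\in\Fq[T]$, and fix an $A_5$-extension of $\Fq(T)$. If $q$ exceeds an absolute constant, there are infinitely many monic primes $P$ with $P+h_1$ prime. Among those of degree tending to infinity, the proportion for which both $P$ and $P+h_1$ split completely tends to $1/3600$.

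\begin{corollary}\label{cor:satotate}
Theorem~\ref{thm:main}(2) holds whenever the $E_a$ have good reduction on $\Gamma_a$. In particular, for every $\varepsilon>0$ there is $q_1(n,\varepsilon)$ with the following property. If $q\ge q_1(n,\varepsilon)$ and $N$ is large, then the proportion of $f\in\mathcal P$ for which $(\vartheta_a(f))_a$ lies in a given product of intervals is within $\varepsilon$ of the Sato--Tate measure of that product.
\end{corollary}

\begin{proof}
Normalize $H^1(E_a)$ to have weight $0$. Its geometric monodromy is Zariski dense in $\mathrm{SL}_2$ \cite[3.5.5]{Weil2}, so its symmetric powers are irreducible on each geometric component of $\Gamma_a$. A polynomial of degree less than $r$ in each $\cos\vartheta_a$ is a linear combination of products of traces of $\Sym^{m_a}H^1(E_a)$ with $m_a<r$. The coefficient of the term with all $m_a=0$ is its Sato--Tate integral. Apply Theorem~\ref{thm:traces} with $\kappa=n^2$.

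For the last assertion, bound the indicator function above and below by polynomials in the $\cos\vartheta_a$ whose integrals are within $\varepsilon/2$ of its own. After rounding the endpoints to a fine grid, finitely many polynomials suffice, so their degrees are bounded in terms of $n$ and $\varepsilon$.
\end{proof}

\end{document}
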